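\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Strong factorization of $H^1$]
{Strong factorization of the real Hardy space\\
through generalized $L^p$ spaces\\ with variable exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
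The weak factorization of Coifman, Rochberg, and Weiss is shown to need only one
term and one Riesz transform. For $n\ge2$, every $f\in H^1(\R^n)$ equals
$gR_1h+hR_1g$ with complex valued $g,h\in L^2(\R^n)$. The factors can also be taken
from any dual pair of reflexive variable Lebesgue spaces on which the maximal
operator is bounded.
\end{abstract}

\maketitle

\section{Introduction}
Let $R_1,\dots,R_n$ be the Riesz transforms
$$
R_kf(x):=c_n\,\text{P.V.}\int_{\R^n}\frac{x_k-y_k}{|x-y|^{n+1}}f(y)dy,
$$
and let $H^1(\R^n)$ be the real-variable Hardy space of those $f\in L^1(\R^n)$
whose Riesz transforms are integrable. Throughout the paper functions take complex
values. The commutator $[b,R_k]g:=bR_kg-R_k(bg)$ satisfies
\begin{equation}\label{eq:pairing}
\int_{\R^n}h\,[b,R_k]g\,dx=\int_{\R^n}b\,(gR_kh+hR_kg)\,dx.
\end{equation}

Coifman, Rochberg, and Weiss \cite{CRW} proved that the $BMO$ norm $\|b\|_*$ is
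comparable to the sum of the norms of $[b,R_k]$ on $L^2(\R^n)$. In view of
\eqref{eq:pairing}, this is dual to their \textit{weak factorization}: every
$f\in H^1(\R^n)$ can be written as
\begin{equation}\label{eq:weak}
f=\sum_{k=1}^n\sum_{j=1}^\infty(g_{jk}R_kh_{jk}+h_{jk}R_kg_{jk})
\end{equation}
with $\sum_{j,k}\|g_{jk}\|_{L^2}\|h_{jk}\|_{L^2}\le C\|f\|_{H^1}$.
Uchiyama \cite{U1} gave a constructive proof in which a single singular integral
suffices, but the series remains infinite.

On the line a real function $f\in H^1(\R)$ needs only one term, because an
analytic function of class $H^1$ is a product of two analytic functions of class
$H^2$. This argument has no counterpart for $n\ge2$, and \eqref{eq:weak} has been
regarded as the substitute for it (see, e.g., the introduction of \cite{DLWY}).
One may ask whether \textit{strong factorization}, that is, \eqref{eq:weak} with
one term, holds nevertheless. Commutator norms cannot decide this, since they see
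only the closed convex hull of the set of single terms. The parallel question for
Jacobians was raised by Coifman, Lions, Meyer, and Semmes \cite{CLMS} (see
\cite{Hy} for its relation to commutators), and a negative answer has just been
given in \cite{Jac}. We shall show that for the Riesz transforms the answer is
positive.

We work in generalized $L^p$ spaces with variable exponent. For a measurable
function $p:\R^n\to[1,\infty)$, the space $L^{p(\cdot)}(\R^n)$ is defined by the
norm
$$
\|f\|_{L^{p(\cdot)}}:=\inf\Big\{\lambda>0:\int_{\R^n}|f(x)/\lambda|^{p(x)}dx\le1\Big\}.
$$
We write $p\in\mathcal{M}(\R^n)$ if
$1<\operatorname{ess\,inf}p\le\operatorname{ess\,sup}p<\infty$ and the
Hardy-Littlewood maximal operator $M$ is bounded on $L^{p(\cdot)}(\R^n)$. By
Diening's theorem \cite[Theorem~8.1]{Di}, the conjugate exponent $p':=p/(p-1)$
then lies in $\mathcal{M}(\R^n)$ too. Karlovich and Lerner \cite{KL} extended the
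commutator theorem to these spaces. For more general Banach function spaces, lower
bounds for commutators were obtained in \cite{CC} and weak factorizations in
\cite{ZTZ}.

We prove the following theorem.
\begin{theorem}\label{Main}
Let $n\ge2$, $1\le k\le n$, and $p\in\mathcal{M}(\R^n)$.
\begin{enumerate}
\item[{\rm (a)}]
If $g\in L^{p(\cdot)}(\R^n)$ and $h\in L^{p'(\cdot)}(\R^n)$, then
$$
\|gR_kh+hR_kg\|_{H^1}\le C_p\|g\|_{L^{p(\cdot)}}\|h\|_{L^{p'(\cdot)}}.
$$
\item[{\rm (b)}]
For every $f\in H^1(\R^n)$ there exist complex valued functions
$g\in L^{p(\cdot)}(\R^n)$ and $h\in L^{p'(\cdot)}(\R^n)$ such that
$$
f=gR_kh+hR_kg\quad\text{a.e.},\qquad
\|g\|_{L^{p(\cdot)}}\|h\|_{L^{p'(\cdot)}}\le C_p'\|f\|_{H^1}.
$$
\end{enumerate}
\end{theorem}

Part (a) is only the dual form of \cite[Theorem~1.1(a)]{KL}. Part (b) appears to
be new even for $p(\cdot)\equiv2$.

The proof of Part (b) starts from the fact that $gR_1h+hR_1g=0$ if $g$ has its
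frequencies on a circular half-cone about the first axis and $h$ has them on the
opposite half-cone. From slowly modulated waves of this kind we build one pair
$(g,h)$, adapted to $f$, which is large although $gR_1h+hR_1g$ is small. The main
step is a lower bound for the commutator \textit{tested on these two functions
only}. By duality it solves the equation linearized at $(g,h)$, and a fixed point
theorem takes care of the quadratic remainder.

Adding oscillations scale by scale is an old device; see Nash \cite{Nash},
Aleksandrov \cite{Al}, and Uchiyama \cite{U2}. We measure the oscillation of $b$
as in Wilson's intrinsic square function \cite{Wi}. As in \cite{KL}, the exponent
enters only through reflexivity and the boundedness of $M$ on the space and its
dual.

Our factors are complex valued even if $f$ is real. Whether they can then be
chosen real remains open.

In Section~\ref{sec:aux} we construct the pair $(g,h)$ on the torus and prove the
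lower bound. Theorem~\ref{Main} is deduced in Section~\ref{sec:proof}, and
Section~\ref{sec:concluding} comments on its scope.

\section{Auxiliary results}
\label{sec:aux}
By symmetry we may take $k=1$. Let $T:=iR_1$. This is the Fourier multiplier
$\sigma(\zeta):=\zeta_1/|\zeta|$, and it acts on periodic functions with the
convention $\sigma(0):=0$. Put $T_\pm:=T\pm2^{-1/2}$ and
\begin{equation}\label{eq:Pi}
\Pi(g,h):=gTh+hTg=hT_-g+gT_+h.
\end{equation}
We write $e_\zeta(y):=e^{2\pi i\zeta\cdot y}$, $\br{y}:=1+|y|$, and
$\Phi_t:=t^{-n}\Phi(\cdot/t)$. The spectrum $\spec F$ is the support of
$\widehat F$. By $\cS$ we denote the Schwartz class, and by $\cS_0$ the set of
$F\in\cS$ with compact spectrum not containing the origin.

\subsection{Admissible spaces}
A Banach function space $X$ on $\R^n$ or on a torus is called
\textit{admissible} if it is reflexive and $M$ is bounded on $X$ and on its
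associate space $X'$. If $p\in\mathcal{M}(\R^n)$, then $L^{p(\cdot)}(\R^n)$ is
admissible, and its associate space is $L^{p'(\cdot)}(\R^n)$ up to an equivalent
norm. We use the following standard facts. Their constants depend on $X$ only
through the two norms of $M$.

By the Rubio de Francia algorithm, every function in $X$ or $X'$ has an $A_1$
majorant of comparable norm. By the reverse H\"older inequality there is therefore
an $r>1$ such that $M_rF:=M(|F|^r)^{1/r}$ is bounded on $X$ and $X'$.

If $\|F\|_{L^2(w)}\le C(w)\|H\|_{L^2(w)}$ for all $w\in A_2$, with $C(w)$ controlled
by the $A_2$ constant, then $\||F|^q\|_X\le C_q\||H|^q\|_X$ for $1\le q<\infty$
(extrapolation, see \cite[Chapters~3 and~4]{CMP}). In particular, $T$ is bounded
on $X$ and $X'$, and $M$, acting termwise, is bounded in the norm
$$
\|(F_j)\|_{X,q}:=\Big\|\Big(\sum_j|F_j|^2\Big)^{q/2}\Big\|_X^{1/q}.
$$

Finally, by Lozanovski{\u\i}'s theorem \cite{Lo}, every nonnegative $F\in L^1$ is
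a product $\varphi\varphi'$ of nonnegative functions with
$\|\varphi\|_X\|\varphi'\|_{X'}\le2\|F\|_{L^1}$.

\begin{lemma}\label{le:weak}
Let $X$ be admissible. If $g_l\to g$ weakly in $X$ and $h_l\to h$ weakly in $X'$,
then $\Pi(g_l,h_l)\to\Pi(g,h)$ in the sense of distributions.
\end{lemma}
\begin{proof}
For $b\in C_c^\infty$ we have $\int b\,\Pi(g,h)=\int h[b,T]g$. The kernel of
$[b,T]$ is continuous off the diagonal and is $O(|x-y|^{1-n})$. The region
$|x-y|<\delta$ contributes at most $C\delta\int|h|Mg$. On $\R^n$, the region
$|x|+|y|>1/\delta$ contributes $o(1)\|g\|_X\|h\|_{X'}$ as $\delta\to0$, because
$\br{x}^{-n}$ belongs to $X\cap X'$ and both norms are absolutely continuous.
What is left is a continuous compactly supported kernel, which is uniformly
approximated by kernels of finite rank.
\end{proof}

\subsection{Averages and oscillations}
In the rest of this section $X$ is an admissible space on
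$\T^n:=\R^n/\mathbb{Z}^n$, and $b\in C^\infty(\T^n)$. Fix an integer $m>64r'$ and
put $q:=16(n+1)m$. We shall choose, in this order, a small number $\tau>0$, a large
power of two $A$, and a large integer $j_0$. Set
$$
K:=A^m,\qquad B:=K^2,\qquad N:=B^{j_0},\qquad t_j:=B^{-j}.
$$
Thus $B^{(n+1)/q}=A^{1/8}$. Constants $C$ depend only on $n$ and on the norms of
$M$. Constants $C_\tau$ may also depend on $\tau$, and constants $C_A$ on $\tau$
and $A$. \textit{None of them depends on $N$.} We always assume that $A$ is large
enough in terms of $\tau$, and $N$ in terms of $A$.

Fix an even $\Phi\in\cS$ with $\widehat\Phi=1$ for $|\zeta|\le1$ and
$\widehat\Phi=0$ for $|\zeta|\ge2$. Let
$$
S_jF:=F*\Phi_{t_j},\quad \Delta_j:=S_j-S_{j-1},\quad
P_jF:=F*(\Phi_{t_{j+1}/3}-\Phi_{4t_{j-1}}).
$$
The multiplier of $P_j$ equals one for $B^{j-1}/2\le|\zeta|\le3B^{j+1}$ and
vanishes unless $B^{j-1}/4\le|\zeta|\le6B^{j+1}$. Put
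$$
\cA_jF(x):=\int_{\R^n}|F(x+t_jy)|\,\mathbf{k}(y)dy,\qquad
\mathbf{k}(y):=\br{y}^{-n-1}\br{y/B}^{-3n-4}.
$$
Then $\cA_jF\le CMF$, $\cA_j\cA_jF\le C\cA_jF$, and $\cA_{j\pm1}F\le C_A\cA_jF$.
Since $\mathbf{k}(y)\ge\br{y}^{-4n-5}$, a function $F$ with spectrum in
$\{t_j|\zeta|\le c\}$ satisfies
\begin{equation}\label{eq:Bernstein}
|\partial_y^\alpha[F(x+t_jy)]|\le C_{c,\alpha}\br{y}^{4n+5}\cA_jF(x).
\end{equation}

Let $\mathcal{T}$ be the class of smooth functions $\varphi$ supported in the unit
ball with $\int\varphi=0$ and $\|\varphi\|_{C^{n+3}}\le1$. For $j\ge0$ put
$$
b_{j,x}(F):=\int_{\R^n}b(x+t_jy)F(y)dy,\qquad
\gamma_j(x):=\sup_{\varphi\in\mathcal{T}}|b_{j,x}(\varphi)|.
$$

\begin{lemma}\label{le:pairing}
There is a Schwartz seminorm $\|\cdot\|_\cS$, depending only on $n$, such that the
following holds.
\begin{enumerate}
\item[{\rm (a)}] If $F\in\cS$ and $\int F=0$, then
$|b_{j,x}(F)|\le\|F\|_\cS\,\cA_j\gamma_j(x)$.
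\item[{\rm (b)}] If $\varphi\in\mathcal{T}$, then
$|b_{j,x}(\varphi-\varphi*\Phi_{1/B})|\le CB^{-1}\cA_j\gamma_{j+1}(x)$.
\item[{\rm (c)}] Let $F$ and $U$ be trigonometric polynomials with spectra in
$\{1/c\le t_j|\zeta|\le c\}$ and $\{t_j|\zeta|\le c\}$, respectively. Then
\begin{align*}
\Big|\int_{\T^n}bF\Big|&\le C_c\int_{\T^n}|F|\,\cA_j\gamma_j,\\
\Big|\int_{\T^n}b\,\Pi(F,U)\Big|&\le
C_c\int_{\T^n}|F|\,\cA_j(|U|+|TU|)\,\cA_j\gamma_j.
\end{align*}
The last inequality also holds for $U\in\cS_0$ with such a spectrum, if both
integrals are taken over $\R^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi$ be smooth, supported in the unit ball, and of integral one. If
$F=\dv Z$, then $F=\int\dv(\phi(\cdot-z)Z)dz$. Hence, for rapidly decreasing $F$
and $Z$,
\begin{equation}\label{eq:div}
|b_{j,x}(F)|\le C\int_{\R^n}\gamma_j(x+t_jz)\,\|(F,Z)\|_{C^{n+3}(\{|y-z|\le1\})}dz.
\end{equation}
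A Schwartz function of integral zero is the divergence of a Schwartz field that
depends on it linearly and continuously. This gives (a).

For (b), let $\widehat\Psi:=-(1-\widehat\Phi)/(4\pi^2|\zeta|^2)$. The functions
$\Psi$ and $\nabla\Psi$ are integrable and decrease rapidly at infinity. With
$\varphi^B:=\varphi(\cdot/B)$ we have
$$
F:=\varphi^B-\varphi^B*\Phi=\dv Z,\qquad Z:=\Psi*\nabla\varphi^B.
$$
Every derivative of $F$ or $Z$ of order between $0$ and $n+3$ can be written with
at least one and at most $n+3$ derivatives on $\varphi^B$. So it is bounded by
$CB^{-1}\br{y/B}^{-4n-5}$. Since
$b_{j,x}(\varphi-\varphi*\Phi_{1/B})=B^{-n}b_{j+1,x}(F)$, assertion (b) follows
from \eqref{eq:div}.

For (c), write $F=F*\Psi_{t_j}$, where now $\Psi\in\cS_0$ depends only on $c$. The
first inequality follows from (a). For the second one we use
$$
\Pi(F,U)=\int_{\R^n}F(z)\,\Pi(\Psi_{t_j}(\cdot-z),U)\,dz.
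$$
The function $\Pi(\Psi,U(z+t_j\cdot))$ has integral zero, as $T$ is antisymmetric.
By \eqref{eq:Bernstein} its seminorm is at most $C_c\cA_j(|U|+|TU|)(z)$, and (a)
applies again.
\end{proof}

\subsection{Waves on the light cone}
Write $\zeta=(\zeta_1,\zeta')$, and put
$$
L(\zeta,\xi):=\zeta_1\xi_1-\zeta'\cdot\xi',\qquad
\Gamma:=\{\zeta:\zeta_1=|\zeta'|\},\qquad \Box:=L(\nabla,\nabla).
$$
Away from the origin, the multiplier of $T_-$ vanishes exactly on $\Gamma$ and
that of $T_+$ on $-\Gamma$. Also $\Box=2T_-T_+\nabla^2$, where $\nabla^2$ is the
Laplacian. Let $\mathbf{e}_1,\dots,\mathbf{e}_n$ be the standard basis and
$$
\Xi:=\{\mathbf{e}_1\pm\mathbf{e}_k:2\le k\le n\}\subset\Gamma,\qquad
G:=\sum_{\xi\in\Xi}c_\xi e_\xi.
$$
We take $c_{\mathbf{e}_1+\mathbf{e}_2}=1$, $c_{\mathbf{e}_1-\mathbf{e}_2}=1/4$,
and the other coefficients positive and so small that
\begin{equation}\label{eq:G}
1/2\le|G|\le3/2,\qquad |L(\nabla G,\nabla G)|\ge1.
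\end{equation}
This is possible because, without the other coefficients, $L(\nabla G,\nabla G)$
equals $-4\pi^2e_{2\mathbf{e}_1}$.

By a \textit{model} we mean a pair
$$
\fg(y)=g_*+\mu\,G(20(y+y_0)),\qquad \fh(y)=h_*+\mu'\,\overline{G(y+y_0)},
$$
where $y_0\in\T^n$, $\mu,\mu'\in[0,1]$, and $g_*,h_*\in\mathbb{C}$ satisfy
\begin{gather*}
\tfrac14-\mu\le|g_*|\le\tfrac32(1-\mu),\qquad
\tfrac14-\mu'\le|h_*|\le\tfrac32(1-\mu'),\\
\mu=0\quad\text{or}\quad\mu'\ge\tfrac78.
\end{gather*}
The set of these parameters is compact. Note that $|\fg|\ge1/4$ if $\mu=0$ or
$\mu\ge7/8$, that $|\fg|\ge1/16$ if $\mu\le1/16$, and similarly for $\fh$.
Therefore every model satisfies, with an absolute constant $c_0>0$,
\begin{equation}\label{eq:alternative}
\inf|\fg|\ge c_0\qquad\text{or}\qquad
\min\big\{\inf|\fh|,\ \inf|L(\nabla\fg,\nabla\fg)|\big\}\ge c_0,
\end{equation}
and the same is true with $\fg$ and $\fh$ interchanged.

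\begin{lemma}\label{le:density}
For every model with $\mu'>0$, each $F\in\cS$ of integral zero is a limit in $\cS$
of functions $\fh T_-u+\fg T_+v$ with $u,v\in\cS_0$.
\end{lemma}
\begin{proof}
We may assume that $y_0=0$. Let a tempered distribution $\beta$ annihilate all
these functions. By the Hahn-Banach theorem it suffices to show that $\beta$ is
constant. Put $U:=\beta\fg$ and $V:=\beta\fh$. Away from the origin,
\begin{equation}\label{eq:UV}
(\sigma-2^{-1/2})\widehat U=0,\qquad(\sigma+2^{-1/2})\widehat V=0.
\end{equation}
In particular, $\spec U\subset\Gamma$ and $\spec V\subset-\Gamma$.

For $\zeta\in\Gamma\setminus\{0\}$ choose $\xi=\xi(\zeta)\in\Xi$ minimizing
$\zeta'\cdot\xi'$. Then $\zeta'\cdot\xi'\le0$, so $L(\zeta-\xi,\zeta-\xi)<0$ and
$\zeta-\xi\notin\pm\Gamma$. Also $\zeta-\xi+\eta\notin\Gamma$ for
$\eta\in\Xi\setminus\{\xi\}$, because $|\zeta'-\xi'+\eta'|>|\zeta'|$. Hence, near
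$\zeta-\xi$, only one of the translates of $\widehat U$ that make up
$\widehat{\fh U}$ can be nonzero. This proves the first of the implications
\begin{equation}\label{eq:spectra}
\begin{split}
0\ne\zeta\in\spec U\ &\Longrightarrow\ \zeta-\xi(\zeta)\in\spec(\fh U),\\
0\ne-\zeta\in\spec V\ &\Longrightarrow\ 20\xi(\zeta)-\zeta\in\spec(\fg V)
\quad\text{if }\mu>0.
\end{split}
\end{equation}
The second one follows by conjugation and dilation.

We claim that $\beta$ is a polynomial. Observe that $\fh U=\fg V$. If $\mu=0$,
this distribution has spectrum in $-\Gamma$. So \eqref{eq:spectra} shows that
$U=g_*\beta$ has spectrum in $\{0\}$, and $g_*\ne0$.

Let $\mu>0$, so that $|\fh|\ge1/4$. The function $\eta\mapsto|\eta'|-\eta_1$ is at
most $2$ on $\spec(\fh U)$, and at least $\zeta_1$ at the point
$20\xi(\zeta)-\zeta$. By \eqref{eq:spectra}, $\spec V\subset\{|\zeta|\le3\}$.
Applying \eqref{eq:spectra} again, we get
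$$
U=\sum_{\xi\in\Xi\cup\{0\}}e_{20\xi}U_\xi,\qquad \spec U_\xi\subset\{|\zeta|\le5\}.
$$
The balls of radius $7$ about the points $20\xi$ are disjoint. So $\fh U=\fg V$
yields $\fh U_\xi=\mu c_\xi V$, that is, $U_\xi=\mu c_\xi\beta$ for $\xi\in\Xi$.
Thus every $\zeta\in\spec\beta$ satisfies $|\zeta|\le5$ and
$L(\zeta,\zeta)+40L(\xi,\zeta)=0$ for all $\xi\in\Xi$. This forces first
$\zeta'=0$ and then $\zeta_1=0$, which proves the claim.

Now the second equation in \eqref{eq:UV} gives $\Box(\beta e_{-\xi})=0$, that is,
$\Box\beta=4\pi iL(\xi,\nabla\beta)$, for all $\xi\in\Xi$. The homogeneous part
$\beta_0$ of highest degree therefore satisfies $L(\xi,\nabla\beta_0)=0$. Since
$\Xi$ spans $\R^n$, the polynomial $\beta$ is constant.
\end{proof}

\subsection{Construction of amplitudes}
For $j>j_0$ let $\cQ_j$ be the standard partition of $\T^n$ into cubes of side
$Nt_j$, and let $\cQ_j:=\{\T^n\}$ for $0\le j\le j_0$. The elements of $\cQ_j$ are
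the \textit{cells} of generation $j$. The one containing $x$ is denoted by
$Q_j(x)$. The average of $F$ over $Q$ is denoted by $F_Q$.

In the next statement $a_j$ and $a_j'$ will be the sizes of $g$ and $h$ at scale
$t_j$, and $\vartheta_j$ tells to what extent the waves of length $t_j$ are
switched on. Where $0<\vartheta_j<1$ these waves may create zeros, and such places
are covered by the next generation. The function $\beta_j$ will control tails.

\begin{prop}\label{pr:amplitudes}
Let $D\in X$ and $D'\in X'$ be positive functions of norm at most $3$. There are
Lipschitz functions $a_j,a_j'>0$ and $0\le\vartheta_j,\beta_j\le1$ on $\T^n$,
$j\ge0$, with the following properties.
\begin{enumerate}
\item[{\rm (i)}] The functions $a_0,a_0'$ are constant and $\vartheta_0=1$. If
$0<\vartheta_j(x)<1$, then $\vartheta_{j+1}(x)=1$.
\item[{\rm (ii)}] For $j\ge1$, the ratios $a_j/a_{j-1}$ and $a_j'/a_{j-1}'$ lie
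between $A^{(2\vartheta_j-1)_+}$ and $B^{n+1}$. The first equals $1$ where
$\vartheta_j\le1/2$. The second equals $1$ where $\vartheta_j=0$ and is at least
$A$ where $\vartheta_j\ge1/2$.
\item[{\rm (iii)}] For $j\ge1$, the logarithms of these ratios and $\vartheta_j$
have Lipschitz constants at most $C_A/(Nt_j)$. Moreover, $\beta_j\ge1/C$ where
$\vartheta_j>0$, and $\beta_j(x+Nt_jy)\le\br{y}^{n+1}\beta_j(x)$.
\item[{\rm (iv)}] The sum of $\beta_j(x)$ over any interval of indices on which
$\vartheta_j(x)<1$ is at most $C_A$.
\item[{\rm (v)}] On every $Q\in\cQ_j$ we have $a_j\ge D_Q$ and $a_j'\ge D'_Q$. The
functions $a_\infty:=\sup_ja_j$ and $a'_\infty:=\sup_ja_j'$ satisfy
$\|a_\infty\|_X+\|a_\infty'\|_{X'}\le C_A$.
\item[{\rm (vi)}] Each of $a_j,a_j'\in C(\T^n)$ depends continuously on
$D,D'\in L^1(\T^n)$.
\end{enumerate}
\end{prop}
\begin{proof}
\textit{Definitions.} Let $d(Q)$ and $d'(Q)$ be the largest averages of $D$ and
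$D'$ over the cells containing $Q$, and let $\cut t:=\min\{1,t_+\}$. For
$j\le j_0$ put $a_j:=K^2d(\T^n)$, $a_j':=K^2d'(\T^n)$, $\beta_j:=0$, and
$\vartheta_j:=0$, except that $\vartheta_0:=1$. Put also
$\lambda(\T^n):=y_k(\T^n):=0$ for $k=0,1,\dots$.

Let $j>j_0$. For $Q\in\cQ_j$ with center $x_Q$ and parent
$\widehat Q\in\cQ_{j-1}$ define recursively
\begin{align*}
\lambda(Q)&:=\lambda(\widehat Q)+\log_K\frac{d(Q)d'(Q)}{d(\widehat Q)d'(\widehat Q)}
+\frac{\beta_{j-1}(x_{\widehat Q})}{K},\\
y_k(Q)&:=2y_k(\widehat Q)+(\lambda(Q)-k)_+,\\
\theta_1(Q)&:=\max_{k\ge0}\,\cut\min\{y_k(Q),2-y_k(\widehat Q)\},\\
\theta_2(Q)&:=\max_{P\in\cQ_{j-1}}\cut\big(3-|\Theta_P(x_Q)|\big)
\qquad(\theta_2:=0\text{ if }j=j_0+1),\\
\theta(Q)&:=\max\{\theta_1(Q),\theta_2(Q)\},\\
\Theta_Q(x)&:=1+K\Big(2\theta(Q)-\frac32-\frac{|x-x_Q|_\infty}{Nt_j}\Big).
\end{align*}
Distances are taken on the torus. The quantity $\theta_1$ is a continuous
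substitute for stopping when $\lambda$ crosses an integer. Call $Q$ \textit{live}
if $\theta(Q)>1/2$. With maxima over $Q\in\cQ_j$, an empty maximum being zero, set
\begin{gather*}
\vartheta_j:=\max_Q\cut\Theta_Q,\qquad
\beta_j(x):=\max_{Q\text{ live}}\br{(x-x_Q)/(Nt_j)}^{-n-1},\\
a_j:=a_{j-1}\max_Q\alpha(Q)^{\cut(2\Theta_Q-1)},\qquad
a_j':=a_{j-1}'\max_Q\alpha'(Q)^{\cut(2\Theta_Q)}.
\end{gather*}
Here $\alpha(Q):=\max\{A,K^2d(Q)/\inf_Qa_{j-1}\}$, and $\alpha'(Q)$ is defined in
the same way from $d'$ and $a'_{j-1}$. Property (vi) is clear from these formulas.

\textit{Pointwise properties.} If $Q$ is not live, then $\Theta_Q\le-3$. In all
cases $\Theta_Q\le1$ off $Q$ and $\Theta_Q\le-3$ off $2Q$. If $\theta(Q)=1$, then
$\Theta_Q\ge1$ on $Q$, so that $\vartheta_j=1$, $a_j\ge K^2d(Q)$, and
$a_j'\ge K^2d'(Q)$ there. Since $K\le B$,
\begin{equation}\label{eq:collar}
Q\in\cQ_j,\quad0<\Theta_Q(x)\le1\quad\Longrightarrow\quad\theta_2(Q_{j+1}(x))=1.
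\end{equation}
This gives (i).

Along a decreasing chain of cells $\lambda$ does not decrease. Suppose that
$k+1\le\lambda(Q)<k+2$ with $k\ge0$. Then $y_k(Q)\ge1$, and the largest cell
$Q^*\supset Q$ with $y_k(Q^*)\ge1$ has $\theta_1(Q^*)=1$ and $\lambda(Q^*)>k$. If
$\lambda(Q)<1$, let $Q^*:=\T^n$. In both cases $\lambda(Q)-\lambda(Q^*)<2$. As
$\beta_j$ is comparable to $\beta_j(x_P)$ on $P\in\cQ_j$, this proves (iv). It
also gives $d(Q)\le K^2d(Q^*)$, whence $a_j\ge d(Q)$ on $Q\in\cQ_j$. Likewise
$a_j'\ge d'(Q)$, which is the first part of (v). Since $d(Q)\le B^nd(\widehat Q)$,
we obtain $A\le\alpha(Q)\le B^{n+1}$, and the same for $\alpha'(Q)$. Properties
(ii) and (iii) follow.

\textit{Counting live cells.} Let $Q\in\cQ_j$, $j\ge j_0$, and $x\in Q$. Among the
cells $Q_i(x)$ with $i>j$, let $\nu_Q(x)$ be the number of live ones and
$\nu_Q'(x)$ the number of those with $\theta_2>0$. Put
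$$
\rho_Q(x):=\sup_{i\ge j}\frac{d(Q_i(x))d'(Q_i(x))}{d(Q)d'(Q)}.
$$
If $\theta_1(P)>1/2$, then $y_k(P)>1/2$ and $y_k(\widehat P)<3/2$ for some $k$.
Such a $k$ satisfies $\lambda(\widehat P)-3/2<k<\lambda(P)$. It serves at most
three cells of a chain, because $y_k$ at least doubles at each step. Hence
\begin{equation}\label{eq:count}
\nu_Q\le8+3\log_K\rho_Q+\frac CK\sum_{i\ge j}\beta_i+\nu_Q'.
\end{equation}
The weak type $(1,1)$ inequality for cell averages gives
$|\{\rho_Q>s\}|\le2s^{-1/2}|Q|$ for $s\ge1$.

Let $\nu$ be the supremum of the averages $(\nu_Q)_Q$. Considering separately the
live cells inside and outside $3Q$, we get
$\int_Q\sum_{i\ge j}\beta_i\le C(1+\nu)|Q|$. A live cell $P$ makes $\theta_2$
positive only on cells that lie in a cubical shell of measure at most $C|P|/K$
inside $3P$. Therefore $\int_Q\nu_Q'\le C(1+\nu)|Q|/K$. Now \eqref{eq:count} gives
$\nu\le C+C(1+\nu)/K$, so $\nu\le C$. To justify the absorption, one first counts
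only generations up to a fixed one, for which the same inequalities hold.

By \eqref{eq:count} and Chebyshev's inequality,
$|\{\nu_Q\ge16\}|\le CK^{-1/2}|Q|$. We repeat this estimate in the cells at which
the count reaches $16,32,\dots$, and obtain
$|\{\nu_Q\ge16l\}|\le(CK^{-1/2})^l|Q|$. Since $m>64r'$, it follows that
\begin{equation}\label{eq:exp}
\int_QA^{2r'\nu_Q}\le C_A|Q|.
\end{equation}

\textit{The norm estimate.} For $P\in\cQ_j$, the oscillation of $\log a_{j-1}$ on
$3P$ is at most $CKB^{-1}\log B\le\log2$. So if $\vartheta_j(x)>0$ and $j>j_0$,
then for some $P\in\cQ_j$ with $x\in2P$,
$$
a_j(x)\le\max\{Aa_{j-1}(x),2K^2d(P)\},\qquad d(P)\le C\inf_{Q_j(x)}MD.
$$
In this case $Q_j(x)$ or $Q_{j+1}(x)$ is live, by \eqref{eq:collar}. Consequently,
$$
a_\infty\le C_A\sup_Q\big(\inf_QMD\big)A^{2\nu_Q}\chi_Q
\le C_A\sum_{k\in\mathbb{Z}}2^k\sum_{Q\in\mathcal{F}_k}A^{2\nu_Q}\chi_Q,
$$
where $\mathcal{F}_k$ consists of the maximal cells with $\inf_QMD>2^k$. By
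\eqref{eq:exp} and H\"older's inequality, for $\varphi\in X'$,
$$
\int a_\infty|\varphi|\le C_A\sum_k2^k\int_{\{MD>2^k\}}M_r\varphi
\le C_A\|MD\|_X\|M_r\varphi\|_{X'}.
$$
Thus $\|a_\infty\|_X\le C_A$. The estimate for $a_\infty'$ is the same.
\end{proof}

We record two consequences. Given $x$, we split the indices $j\ge0$ into
intervals, called \textit{blocks}, by starting a new one at each $j$ with
$\vartheta_j(x)=1$. Within a block $a_j(x)$ and $a_j'(x)$ vary by a factor at most
$B^{n+1}$, and $\sum\beta_j(x)\le C_A$. From one block to the next both amplitudes
grow by a factor at least $A$. Hence
\begin{equation}\label{eq:betasum}
\sum_{i\le j}\beta_ia_i\le C_Aa_j.
\end{equation}
Next, by (ii) and (iii), the values of $\log(a_i/a_{i-1})$ at $x$ and $x+t_jy$
differ by at most $\min\{(n+1)\log B,\,C_AB^{i-j}|y|/N\}$. Summing over $i\le j$,
we get
\begin{equation}\label{eq:tempered}
|\nabla\log a_j|\le\frac{C_A}{Nt_j},\qquad
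a_j(x+t_jy)\le C_A\br{y/N}^{n+1}a_j(x).
\end{equation}
Both \eqref{eq:betasum} and \eqref{eq:tempered} hold for $a_j'$ as well.

\subsection{An almost null pair}
\label{sec:pair}
Put $a_{-1}:=a'_{-1}:=0$, $E_j:=a_j-a_{j-1}$, $E_j':=a_j'-a_{j-1}'$, and
$$
g_j(x):=(E_j*\Phi_{8t_j})(x)\,G(20x/t_j),\qquad
h_j(x):=(E_j'*\Phi_{8t_j})(x)\,\overline{G(x/t_j)}.
$$
The spectra of $g_j$ and $h_j$ lie within distance $B^j/4$ of $20B^j\Xi$ and
$-B^j\Xi$, respectively. We write $g_{\le j}:=g_0+\dots+g_j$, and use similar
notation for other sums.

By (iii) and \eqref{eq:tempered}, $|\nabla E_j|\le C_A\beta_ja_j/(Nt_j)$ a.e., and
therefore
\begin{equation}\label{eq:freeze}
\begin{split}
|g_j(x+t_jy)-E_j(x)G(20(x/t_j+y))|&+|T_-g_j(x+t_jy)|\\
&\le C_AN^{-1}\beta_j(x)a_j(x)\br{y}^{2n+3}.
\end{split}
\end{equation}
The bound for the second term follows from that for the first one, since $T_-G=0$
and $T_-$ acts on the spectrum of the difference as a convolution with a fixed
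Schwartz function. The same estimate holds for $h_j$, with $E_j'$,
$\overline{G(x/t_j+y)}$, $T_+$, and $a_j'$. In particular, for $j\ge1$,
\begin{equation}\label{eq:size}
|g_j|/a_j+|h_j|/a_j'\le3\chi_{\{\vartheta_j>0\}}+C_AN^{-1}\beta_j.
\end{equation}
By \eqref{eq:freeze} and \eqref{eq:betasum}, $\sum_{i\le j}|g_i|\le2a_j$ and
$\sum_{i\le j}|h_i|\le2a_j'$. So the series
\begin{equation}\label{eq:gh}
g:=\sum_{j\ge0}g_j,\qquad h:=\sum_{j\ge0}h_j
\end{equation}
converge in $X$ and $X'$, and $\|g\|_X+\|h\|_{X'}\le C_A$. By (vi), each Fourier
coefficient of $g$ and $h$ depends continuously on $D$ and $D'$.

\begin{lemma}\label{le:null}
We have $\Pi(g,h)=\sum_{j\ge1}F_j$ in $L^1$, where
$$
\spec F_j\subset\{1\le t_j|\zeta|\le40\},\qquad|F_j|\le C_AN^{-1}\beta_ja_ja_j'.
$$
\end{lemma}
\begin{proof}
Note that $\Pi(g_0,h_0)=0$, and put $F_j:=\Pi(g_j,h_{\le j})+\Pi(g_{<j},h_j)$. The
assertion about the spectrum is immediate. The estimate follows from the second
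formula in \eqref{eq:Pi}, together with \eqref{eq:freeze}, \eqref{eq:size},
\eqref{eq:betasum}, and $\chi_{\{\vartheta_j>0\}}\le C\beta_j$.
\end{proof}

\begin{lemma}\label{le:model}
Fix $x$ and $j\ge0$, and let
$$
\widetilde g(y):=g_{\le j}(x+t_jy)/a_j(x),\qquad
\widetilde h(y):=h_{\le j}(x+t_jy)/a_j'(x).
$$
There is a model $(\fg,\fh)$ with $y_0=x/t_j$, $\mu=E_j(x)/a_j(x)$, and
$\mu'=E_j'(x)/a_j'(x)$ such that
\begin{align*}
|\widetilde g-\fg|+|\widetilde h-\fh|&\le CB^{-1}\br{y}^{2n+3},\\
|T_-\widetilde g|+|T_+\widetilde h|&\le C_AN^{-1}\br{y}^{2n+3}.
\end{align*}
The same bounds hold for the derivatives of any order, up to a factor depending
only on $n$ and the order.
\end{lemma}
\begin{proof}
Put $g_*:=a_j(x)^{-1}\sum_{i<j}E_i(x)G(20x/t_i)$, and define $h_*$ analogously. By
\eqref{eq:G}, $|g_*|\le\frac32(1-\mu)$ and $|h_*|\le\frac32(1-\mu')$. If $\mu>0$,
then $\mu'\ge7/8$ by (ii). If $\vartheta_j(x)=1$, then $\mu,\mu'\ge7/8$. Otherwise,
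by (i), the last $i<j$ with $\vartheta_i(x)>0$ has $\vartheta_i(x)=1$. Then
$E_i(x)\ge\frac78a_{j-1}(x)$, so $|g_*|\ge\frac14(1-\mu)$, and similarly
$|h_*|\ge\frac14(1-\mu')$. Thus we have a model.

The estimates follow by summing \eqref{eq:freeze} over the generations $i\le j$.
Here we use \eqref{eq:betasum} and the fact that the waves with $i<j$ have
Lipschitz constants at most $C/B$ in $y$. The bounds pass to the derivatives
because all the spectra lie in a fixed ball.
\end{proof}

\subsection{A pointwise estimate for oscillations}
Put $\psi_j:=[b,T]g_{\le j}$, $\psi_j':=[b,T]h_{\le j}$, and
$$
W_j:=\{x:a_j(x)=a_{j-1}(x),\ a_j'(x)\le2a_{j-1}'(x)\}.
$$
The set $W_0$ is empty. It is essential below that $C_\tau$ does not depend on $A$.

\begin{prop}\label{pr:pointwise}
For all $j\ge0$,
\begin{align*}
\gamma_j\le{}&C_\tau\Big(\frac{\cA_jP_j\psi_j}{a_j}+\frac{\cA_jP_j\psi_j'}{a_j'}\Big)
+C\tau\cA_j\gamma_j\\
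&+C_\tau B^{-1}\big(\cA_j\gamma_{j+1}+\chi_{W_j}\cA_{j-1}\gamma_{j-1}\big).
\end{align*}
\end{prop}
\begin{proof}
Fix $x$, $j$, and $\varphi\in\mathcal{T}$, and keep the notation of
Lemma~\ref{le:model}. For $u,v\in\cS_0$ the function
$$
\cL(u,v):=\Pi(u,\widetilde h)+\Pi(\widetilde g,v)
=\widetilde hT_-u+\widetilde gT_+v+(uT_+\widetilde h+vT_-\widetilde g)
$$
has integral zero. Call $(u,v)$ \textit{acceptable} if $|u|+|v|\le C_\tau\mathbf{k}$
and both spectra lie in $\{1/(2B)\le|\zeta|\le3B\}$. For such a pair,
\eqref{eq:pairing} gives
$$
|b_{j,x}(\cL(u,v))|\le
C_\tau\Big(\frac{\cA_jP_j\psi_j(x)}{a_j(x)}+\frac{\cA_jP_j\psi_j'(x)}{a_j'(x)}\Big).
$$
For the pairs constructed below, each Schwartz seminorm is at most $C_A$. So the
term $uT_+\widetilde h+vT_-\widetilde g$ has seminorm at most $C_A/N$.

Fix a power of two $\Lambda\ge8/\tau$, depending only on $\tau$. Put
$$
\varphi_1:=\varphi*\Phi_{1/\Lambda},\qquad
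\varphi_2:=\varphi*(\Phi_{1/B}-\Phi_{1/\Lambda}).
$$
Lemma~\ref{le:pairing}(b) handles $\varphi-\varphi_1-\varphi_2$. It remains to
approximate $\varphi_1$ and $\varphi_2$ by functions $\cL(u,v)$ with acceptable
$(u,v)$. Let $\eta$ be a fixed smooth function equal to one for $|y|\le2$ and
supported in $\{|y|<3\}$.

\textit{Step 1: the function $\varphi_2$.} Let $\Lambda\le|\zeta|\le2B$ and
$\zeta_1\ge0$. We claim that
\begin{equation}\label{eq:packet}
\eta e_\zeta=\widetilde g\,e_\zeta U+\widetilde h\,\Box(e_\zeta V),
\end{equation}
where $U,V$ are supported in $\{|y|<3\}$ and
$|\zeta|^{-2}\|U\|_{C^l}+\|V\|_{C^l}\le C_l$ for all $l$. By
Lemma~\ref{le:model}, the alternative \eqref{eq:alternative} holds for
$(\widetilde g,\widetilde h)$ on this ball, with $c_0/2$ in place of $c_0$. In the
first case we take $U=\eta/\widetilde g$ and $V=0$. In the second case we use the
identity
\begin{equation}\label{eq:box}
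\Box(\widetilde g^{\,2}F)-2\widetilde g\,\Box(\widetilde gF)+\widetilde g^{\,2}\Box F
=2L(\nabla\widetilde g,\nabla\widetilde g)F
\end{equation}
with $F:=\eta e_\zeta/\big(2\widetilde hL(\nabla\widetilde g,\nabla\widetilde g)\big)$.
After multiplication by $\widetilde h$ it has the form \eqref{eq:packet}.

Let $U_1,V_1$ be the convolutions of $U,V$ with $\Phi_{8/|\zeta|}$. They differ
from $U,V$ by $O(|\zeta|^{-l})$ in $\cS$, for every $l$. The spectra of
$e_\zeta U_1$ and $e_\zeta V_1$ lie within distance $|\zeta|/4$ of $\zeta$, where
$\sigma\ge-1/3$. So we may define
$$
v_\zeta:=T_+^{-1}(e_\zeta U_1),\qquad u_\zeta:=2T_+\nabla^2(e_\zeta V_1).
$$
Then $T_-u_\zeta=\Box(e_\zeta V_1)$, and
$$
|u_\zeta|+|v_\zeta|\le C|\zeta|^2\mathbf{k},\qquad
\|\eta e_\zeta-\widetilde hT_-u_\zeta-\widetilde gT_+v_\zeta\|_\cS\le C/|\zeta|.
$$
If $\zeta_1<0$, we interchange the roles of $(\widetilde g,T_+,v)$ and
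$(\widetilde h,T_-,u)$.

Integrate $(u_\zeta,v_\zeta)$ against $\widehat{\varphi_2}(\zeta)$, which is
$O(|\zeta|^{-n-3})$. This gives an acceptable pair $(u,v)$. Since
$\|(1-\eta)\varphi_2\|_\cS\le C/\Lambda$, we have
$\|\varphi_2-\cL(u,v)\|_\cS\le C\tau$. By Lemma~\ref{le:pairing}(a), this error
contributes at most $C\tau\cA_j\gamma_j(x)$.

\textit{Step 2: the function $\varphi_1$ when $\mu'<\mu_0$.} The number
$\mu_0\in(0,1/2]$ will depend only on $\tau$. In this case $j\ge1$, $\mu=0$,
$x\in W_j$, and $\vartheta_j(x)<1$. By (i), $\vartheta_{j-1}(x)$ is $0$ or $1$. So
both functions of the model at $(x,j-1)$ have modulus at least $1/4$. Define
$\widetilde g_<$ and $\widetilde h_<$ as $\widetilde g$ and $\widetilde h$, but
with $g_{<j}$ and $h_{<j}$. By Lemma~\ref{le:model} for $j-1$, the functions
$$
\kappa^+:=\eta(\cdot/B)/\widetilde g_<,\qquad\kappa^-:=\eta(\cdot/B)/\widetilde h_<
$$
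are well defined, and $\kappa^\pm(B\cdot)$ are uniformly bounded in $\cS$.

Let $s$ run over the powers of two in $[1/\Lambda,B/2]$. Using a smooth partition
of unity on the sphere, write
$\varphi*(\Phi_s-\Phi_{2s})=\varphi_s^++\varphi_s^-$, where $\pm\sigma\ge-1/10$ on
$\spec\varphi_s^\pm$. Then
$$
\varphi_1=\varphi*\Phi_B+\sum_s(\varphi_s^++\varphi_s^-).
$$
As $\int\varphi=0$, the functions $s^{n+1}\varphi_s^\pm(s\cdot)$ and
$B^{n+1}(\varphi*\Phi_B)(B\cdot)$ are bounded in $\cS$ in terms of $\tau$ only. Put
$$
v:=\sum_sT_+^{-1}\big((\kappa^+*\Phi_{40s})\varphi_s^+\big),\qquad
u:=\sum_sT_-^{-1}\big((\kappa^-*\Phi_{40s})\varphi_s^-\big).
$$
These operators are well defined, since $\pm\sigma\ge-1/3$ and
$2/5\le s|\zeta|\le3$ on the respective spectra. The term with index $s$ and its
image under $T$ are $O(s^{-n-1}\br{y/s}^{-l})$ for every $l$. Hence $(u,v)$ is
acceptable, $|Tu|\le C_\tau\mathbf{k}$, and $\spec u\subset\{|\zeta|\le3\Lambda\}$.

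Consider $F:=\varphi_1-\widetilde h_<T_-u-\widetilde g_<T_+v$. It is the sum of
$\varphi*\Phi_B$, of the functions
$$
F_s:=\varphi_s^+\big(1-\eta(\cdot/B)\big)
+\varphi_s^+\,\widetilde g_<\,(\kappa^+-\kappa^+*\Phi_{40s}),
$$
and of their analogs with the minus sign. In the variable $y/B$, the last factor
is $O((s/B)^l)$ in $\cS$ for every $l$. The first summand gains any power of $s/B$
from the decay of $\varphi_s^+$. Therefore
$\|B^nF_s(B\cdot)\|_\cS\le C_\tau s^{-1}(s/B)^2$, and summation gives
$\|B^nF(B\cdot)\|_\cS\le C_\tau/B$.

Let $H:=\overline{G(\cdot+y_0)}$. By \eqref{eq:freeze}, the functions
$\widetilde g-\widetilde g_<$ and $\widetilde h-\widetilde h_<-\mu'H$ are bounded
by $C_AN^{-1}\br{y}^{2n+3}$, and so are their derivatives. Also $HT_-u=\Pi(H,u)$.
Thus the function
$$
F':=\varphi_1-\cL(u,v)+\mu'\,\Pi(H,u),
$$
which has integral zero, satisfies $\|B^nF'(B\cdot)\|_\cS\le C_\tau/B+C_A/N$. By
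Lemma~\ref{le:pairing}(a) for $j-1$,
$$
|b_{j,x}(F')|\le C_\tau B^{-1}\cA_{j-1}\gamma_{j-1}(x).
$$
By the last assertion of Lemma~\ref{le:pairing}(c),
$|b_{j,x}(\Pi(H,u))|\le C_\tau\cA_j\gamma_j(x)$, where the constant does not depend
on $\mu_0$. We now fix $\mu_0$ so that its product with this constant is at most
$\tau$.

\textit{Step 3: the function $\varphi_1$ when $\mu'\ge\mu_0$.} Such models form a
compact set, and $\{\varphi*\Phi_{1/\Lambda}:\varphi\in\mathcal{T}\}$ is
relatively compact in $\cS$. By Lemma~\ref{le:density} there is a finite set of
pairs $(u,v)\in\cS_0\times\cS_0$, depending only on $n$ and $\tau$, one of which
satisfies
$$
\|\varphi_1-\fh T_-u-\fg T_+v\|_\cS<\tau.
$$
For large $B$ all these pairs are acceptable. By Lemma~\ref{le:model},
$$
\|\varphi_1-\cL(u,v)\|_\cS\le\tau+C_\tau/B+C_A/N\le2\tau,
$$
and Lemma~\ref{le:pairing}(a) completes the proof.
\end{proof}

\subsection{Weighted estimates for partial sums}
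Put
$$
\omega_j:=A^{\vartheta_{j+1}/2}a_j^{1-1/q}a_j',\qquad
\omega_j':=A^{\vartheta_{j+1}/2}a_j(a_j')^{1-1/q}.
$$
Let $(w_j)$ be any of the four sequences $(a_j/\omega_j)$, $(a_j'/\omega_j)$,
$(a_j/\omega_j')$, $(a_j'/\omega_j')$. For $j\ge1$,
\begin{equation}\label{eq:drop}
C_A^{-1}w_{j-1}\le w_j\le w_{j-1},\qquad
w_j\le A^{-1/8}w_{j-1}\quad\text{where }\vartheta_j>0.
\end{equation}
Indeed, the case $\vartheta_j=0$ is obvious. Otherwise (ii) gives
$$
\log_A(w_j/w_{j-1})\le\tfrac18-(2\vartheta_j-1)_++\tfrac12(\vartheta_j-\vartheta_{j+1}),
$$
which is at most $-1/8$ because $\vartheta_j=1$ or $\vartheta_{j+1}=1$. In
particular, $\omega_j$ and $\omega_j'$ do not decrease with $j$.

Let $\rho_j$ stand for $w_j$, $1/\omega_j$, or $1/\omega_j'$. Using the first
inequality in \eqref{eq:tempered} for $|y|\le\sqrt N$ and the second one
otherwise, we get $\rho_j(x)\le2\br{y/B}^{2n+2}\rho_j(x+t_jy)$. Hence
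\begin{equation}\label{eq:commute}
\rho_j\,\cA_jF\le CM(\rho_jF).
\end{equation}
From (iii) we also obtain
\begin{equation}\label{eq:kappa}
\Big|\log\frac{w_j(x+t_jy)}{w_j(x)}\Big|\le\kappa_j(x)\br{y}^{n+2},\qquad
\kappa_j:=\frac{C_A}N\sum_{i\le j+1}B^{i-j}\beta_i.
\end{equation}
Let $\Omega_{j,k}:=\{2^{-k-1}<w_j\le2^{-k}\}$ for $k\in\mathbb{Z}$. By
\eqref{eq:drop}, for given $x$ and $k$ the indices $j$ with $x\in\Omega_{j,k}$
form an interval inside one block. Therefore
\begin{equation}\label{eq:kappasum}
\sum_j\kappa_j\chi_{\Omega_{j,k}}\le C_A/N.
\end{equation}

\begin{lemma}\label{le:partial}
Let $Y$ be $X$ or $X'$. Given a finite sequence $(F_j)$, put
$U_j:=\sum_{i\le j}P_iF_i$. There are functions $Z_k$, $k\in\mathbb{Z}$, such that
$\|(Z_k)\|_{Y,q}\le C\|(w_jF_j)\|_{Y,q}$ and, for all $j\ge0$,
$$
w_j\,\cA_{j+1}(|U_j|+|TU_j|)\le Z_k\quad\text{on }\Omega_{j,k}.
$$
\end{lemma}
\begin{proof}
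Let $\widetilde P_i$ denote $P_i$ or $TP_i$, and put
$F_{il}:=F_i\chi_{\Omega_{i,l}}$. At a point $x\in\Omega_{j,k}$ we estimate
separately the terms with $l\le k+1$ and those with $l\ge k+2$.

The multipliers of $\sum_i\pm\widetilde P_i$ satisfy the Mikhlin conditions
uniformly in $B$ and in the signs. So the weighted Littlewood-Paley inequality
$$
\Big\|\sum_i\widetilde P_iH_i\Big\|_{L^2(w)}^2+\sum_i\|\widetilde P_iH_i\|_{L^2(w)}^2
\le C(w)\sum_i\|H_i\|_{L^2(w)}^2
$$
holds for $w\in A_2$, uniformly in $B$. The functions
$\sum_{i\le j}\widetilde P_iH_i$ and $S_j\sum_i\widetilde P_iH_i$ differ only in
the terms with $|i-j|\le1$. Thus
$$
\sup_j\Big|\sum_{i\le j}\widetilde P_iH_i\Big|
\le CM\Big(\sum_i\widetilde P_iH_i\Big)+C\sup_iM(\widetilde P_iH_i).
$$
By extrapolation, the functions
$V_l:=2^{-l}M(\sup_j|\sum_{i\le j}\widetilde P_iF_{il}|)$ satisfy
$\|(V_l)\|_{Y,q}\le C\|(w_iF_i)\|_{Y,q}$. The terms with $l\le k+1$ contribute at
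most $C\sum_{l\le k+1}2^{l-k}V_l(x)$.

If $i\le j$, $l\ge k+2$, and $x+t_iy\in\Omega_{i,l}$, then
$w_i(x+t_iy)\le w_i(x)/2$. By \eqref{eq:kappa},
$\kappa_i(x)\br{y}^{n+2}\ge\log2$. Moreover,
$$
\cA_{j+1}\widetilde P_iH(x)\le C_A\int_{\R^n}|H(x+t_iy)|\br{y}^{-4n-5}dy.
$$
So, by \eqref{eq:kappasum}, the terms with $l\ge k+2$ contribute at most
$$
C_A\sum_{i\le j}\kappa_i(x)\frac{w_j(x)}{w_i(x)}M(w_iF_i)(x)
\le\frac{C_A}N\sum_{l\le k}2^{l-k}V_l'(x),
$$
where $V_l':=\sup_i\chi_{\Omega_{i,l}}M(w_iF_i)$. Clearly
$\|(V_l')\|_{Y,q}\le C\|(w_iF_i)\|_{Y,q}$. It remains to take for $Z_k$ the sum of
the majorants just obtained and to apply Young's inequality in $k$.
\end{proof}

\subsection{A lower bound for the commutator}
For a sequence $F=(F_j)_{j\ge0}$ put
$$
\|F\|_\omega:=\|(F_j/\omega_j)\|_{X,q}+\|(F_j/\omega_j')\|_{X',q},
$$
and let
$$
\cN(b):=\sup\Big\{\sum_j\int_{\T^n}\gamma_j|F_j|\ :\ \|F\|_\omega\le1\Big\}.
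$$
This quantity is finite, since $\gamma_j\le Ct_j\|\nabla b\|_{L^\infty}$, while
$\|F_j\|_{L^1}\le C_A\|F\|_\omega$ by (v) and H\"older's inequality. By
\eqref{eq:commute} and the symmetry of $\mathbf{k}$,
\begin{equation}\label{eq:dual}
\sum_j\int_{\T^n}|F_j|\,\cA_j\gamma_j\le C\|F\|_\omega\,\cN(b).
\end{equation}

For an integrable function $u$ of mean zero define
\begin{gather*}
H_ju:=\cA_j(|S_ju|+|TS_ju|)+\Big(\sum_{i=0}^j(\cA_i\Delta_iu)^2\Big)^{1/2},\\
u^\flat(x):=\sup_{j\ge0}\ \sup_{y\in Q_j(x)}H_ju(y).
\end{gather*}
Let $\mathcal{K}$ be the set of pairs $(u,v)$ of mean zero with
$\|u^\flat\|_X\le1$ and $\|v^\flat\|_{X'}\le1$. It is convex and balanced. By
\eqref{eq:Bernstein}, $|u|\le Cu^\flat$. Each $H_ju$ depends continuously on
finitely many Fourier coefficients of $u$. By the Fatou property and reflexivity,
$\mathcal{K}$ is therefore weakly compact in $X\times X'$.

\begin{theorem}\label{th:lower}
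The parameters $\tau$ and $A$ can be chosen so that, for all sufficiently large
$N$, the pair \eqref{eq:gh} satisfies
$$
\cN(b)\le C_AN^{n/q}\sup_{(u,v)\in\mathcal{K}}
\Big|\int_{\T^n}b\,\big(\Pi(u,h)+\Pi(g,v)\big)\Big|
$$
for every $b\in C^\infty(\T^n)$. These choices depend only on $n$ and on the norms
of $M$.
\end{theorem}
\begin{proof}
Let $F$ be a finite nonnegative sequence with $\|F\|_\omega\le1$. Multiply the
inequality of Proposition~\ref{pr:pointwise} by $F_j$, integrate, and sum. The
weights $\omega_j,\omega_j'$ do not decrease with $j$, and on $W_j$ they exceed
$\omega_{j-1},\omega'_{j-1}$ by a factor at most $2A^{1/2}$. By
\eqref{eq:commute},
\begin{equation}\label{eq:first}
\sum_j\int\gamma_jF_j\le C_\tau I+\big(C\tau+C_\tau A^{1/2}B^{-1}\big)\cN(b),
\end{equation}
where
$$
I:=\sum_j\int\big(|P_j\psi_j|\,\cA_j(F_j/a_j)+|P_j\psi_j'|\,\cA_j(F_j/a_j')\big).
$$
Choose $V_j$ and $U_j$ of moduli $\cA_j(F_j/a_j)$ and $\cA_j(F_j/a_j')$ so that
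$V_jP_j\psi_j\ge0$ and $U_jP_j\psi_j'\ge0$. By \eqref{eq:commute},
\begin{equation}\label{eq:UjVj}
\|(a_jV_j)\|_\omega+\|(a_j'U_j)\|_\omega\le C.
\end{equation}
Put $v_j:=P_jV_j$, $u_j:=P_jU_j$, $v:=\sum v_j$, and $u:=\sum u_j$. Then
\begin{align}
I&=\sum_j\int b\,\big(\Pi(g_{\le j},v_j)+\Pi(u_j,h_{\le j})\big)\nonumber\\
&=\int b\,\big(\Pi(g,v)+\Pi(u,h)\big)
-\sum_{i\ge1}\int b\,\big(\Pi(g_i,v_{<i})+\Pi(h_i,u_{<i})\big).\label{eq:I}
\end{align}

We show that the last sum is small. The spectrum of $v_{<i}$ lies in
$\{t_i|\zeta|\le6\}$. By Lemma~\ref{le:pairing}(c), with $c=40$, and
\eqref{eq:dual},
$$
\sum_{i\ge1}\Big|\int b\,\Pi(g_i,v_{<i})\Big|\le C\|F'\|_\omega\,\cN(b),\qquad
F_i':=|g_i|\,\cA_i(|v_{<i}|+|Tv_{<i}|).
$$
Apply Lemma~\ref{le:partial} to $(V_j)$, with $w_j=a_j/\omega_j$ and $Y=X$. By
\eqref{eq:size} and \eqref{eq:drop},
$$
F_i'/\omega_i\le\big(3A^{-1/8}\chi_{\{\vartheta_i>0\}}+C_AN^{-1}\beta_i\big)Z_k
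\quad\text{on }\Omega_{i-1,k}.
$$
For given $x$ and $k$, the indices $i$ with $x\in\Omega_{i-1,k}$ form an interval,
and only the last of them can have $\vartheta_i(x)>0$. By (iv) and
\eqref{eq:UjVj},
$$
\|(F_i'/\omega_i)\|_{X,q}\le CA^{-1/8}+C_A/N.
$$
The same argument applies to $\omega_i'$ and $X'$, and to the terms
$\Pi(h_i,u_{<i})$. Thus the last sum in \eqref{eq:I} has modulus at most
$(CA^{-1/8}+C_A/N)\cN(b)$. We now choose $\tau$, then $A$, and then $N$, so that
\eqref{eq:first} yields
\begin{equation}\label{eq:second}
\sum_j\int\gamma_jF_j\le
C_\tau\Big|\int b\,\big(\Pi(g,v)+\Pi(u,h)\big)\Big|+\frac12\cN(b).
\end{equation}

It remains to estimate $u^\flat$ and $v^\flat$. Let $w_j=a_j'/\omega_j$, so that
$1/w_j\le A^{1/2}a_j^{1-1/q}$. We have
$|\Delta_iu|\le C_A\sum_{|j-i|\le2}\cA_jU_j$. By \eqref{eq:drop},
\eqref{eq:commute}, and \eqref{eq:UjVj}, $\|(w_i\Delta_iu)\|_{X,q}\le C_A$. Since
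$S_ju=\sum_{i\le j}P_i\Delta_iu$, Lemma~\ref{le:partial} bounds the first term of
$H_ju$, while \eqref{eq:drop} and \eqref{eq:commute} bound the second one. So
there is a function $Z$ with
$$
\|Z^q\|_X\le C_A,\qquad H_ju\le a_j^{1-1/q}Z\quad(j\ge0).
$$
The values of $H_ju$ on a ball of radius $t_j$ are comparable. We average
$(H_ju)^q$ over such a ball about $y\in Q_j(x)$. In view of \eqref{eq:tempered},
this gives
$$
u^\flat\le C_AN^{n/q}a_\infty^{1-1/q}M(Z^q)^{1/q}.
$$
By (v) and H\"older's inequality, $\|u^\flat\|_X\le C_AN^{n/q}$. In the same way
$\|v^\flat\|_{X'}\le C_AN^{n/q}$. Taking the supremum over $F$ in
\eqref{eq:second}, we obtain the theorem.
\end{proof}

\section{Proof of Theorem \ref{Main}}
\label{sec:proof}
Part (a) is immediate. The function $gR_kh+hR_kg$ is integrable. By
\eqref{eq:pairing} and the estimate
$\|[b,R_k]g\|_{L^{p(\cdot)}}\le C_p\|b\|_*\|g\|_{L^{p(\cdot)}}$ of
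\cite[Theorem~1.1(a)]{KL}, it defines a functional of norm at most
$C_p\|g\|_{L^{p(\cdot)}}\|h\|_{L^{p'(\cdot)}}$ on the closure of $C_c^\infty$ in
$BMO$. The dual of this closure is $H^1(\R^n)$ (see \cite[Section~4]{CW}).

For Part (b) we first prove a periodic version.

\begin{theorem}\label{th:periodic}
Let $X$ be an admissible space on $\T^n$, $n\ge2$. Let $f_0\in H^1(\R^n)$ and
$f:=\sum_{z\in\mathbb{Z}^n}f_0(\cdot+z)$. Then $f=\Pi(g,h)$ for some $g\in X$ and
$h\in X'$ with
$$
\|g\|_X\|h\|_{X'}\le C\|f_0\|_{H^1},
$$
where $C$ depends only on $n$ and on the norms of $M$ on $X$ and $X'$.
\end{theorem}
\begin{proof}
Fix $\tau$ and $A$ as in Theorem~\ref{th:lower}. The number $N$ will be fixed
below, independently of $f$. Put $\varepsilon:=N^{-1/2}$ and
$$
f^\natural(x):=\sup_{j\ge0}\ \sup_{y\in Q_j(x)}
\Big(\sum_{i=0}^j|\Delta_if(y)|^2\Big)^{1/2}.
$$
By the Littlewood-Paley characterization of $H^1$ with Peetre's maximal function
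(see \cite[Section~2.2]{Gr}),
$$
\|f^\natural\|_{L^1(\T^n)}\le\int_{\R^n}
\Big(\sum_{i\ge0}\ \sup_{|y-x|_\infty\le Nt_i}|\Delta_if_0(y)|^2\Big)^{1/2}dx
\le C(A,N)\|f_0\|_{H^1}.
$$
By homogeneity it suffices to find factors of norm at most $C_A$ when
$\|f^\natural\|_{L^1}\le\varepsilon^2/2$. Write $f^\natural=\varphi\varphi'$, where
$\varphi,\varphi'\ge0$ and $\|\varphi\|_X,\|\varphi'\|_{X'}\le\varepsilon$.

Fix $J\in\mathbb{N}$, and define $u^\flat_J$ as $u^\flat$, but with $j\le J$ only.
To a pair $(u,v)\in\varepsilon\mathcal{K}$ we assign
$$
D:=\frac{u_J^\flat+\varphi}{\varepsilon}+\frac1{\|1\|_X},\qquad
D':=\frac{v_J^\flat+\varphi'}{\varepsilon}+\frac1{\|1\|_{X'}},
$$
and the pair $(g,h)$ built from $D$ and $D'$ in Section~\ref{sec:pair}. We claim
that the linear equation
\begin{equation}\label{eq:linear}
\Pi(u',h)+\Pi(g,v')=f-\Pi(g,h)-\Pi(S_Ju,S_Jv)
\end{equation}
has a solution $(u',v')\in\varepsilon\mathcal{K}$.

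Denote the right-hand side by $F$. From (v) and the inequality
$\varphi_Q\varphi'_Q\ge\big((\sqrt{f^\natural})_Q\big)^2$ we get
\begin{equation}\label{eq:control}
\begin{gathered}
H_ju\le\varepsilon a_j,\qquad H_jv\le\varepsilon a_j'\qquad(j\le J),\\
\Big(\sum_{i\le j}|\Delta_if|^2\Big)^{1/2}\le\varepsilon^2a_ja_j'\qquad(j\ge0).
\end{gathered}
\end{equation}
Since $f$, $u$, and $v$ have mean zero, $f=\sum_{j\ge0}\Delta_jf$ and
$$
\Pi(S_Ju,S_Jv)=\sum_{j=0}^J\big(\Pi(\Delta_ju,S_jv)+\Pi(\Delta_jv,S_{j-1}u)\big).
$$
We apply Lemma~\ref{le:pairing}(c) to these two sums and to the sum in
Lemma~\ref{le:null}. By \eqref{eq:control}, \eqref{eq:Bernstein}, and
\eqref{eq:betasum}, there are functions $p_j\ge0$ such that, for all
$b\in C^\infty(\T^n)$,
$$
\Big|\int bF\Big|\le\sum_j\int p_j\,\cA_j\gamma_j,\qquad
\Big(\sum_{i\le j}p_i^2\Big)^{1/2}\le\frac{C_A}Na_ja_j'.
$$
The sum of $(p_j/\omega_j)^2$ over a block with first index $i$ is therefore at
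most $C_AN^{-2}a_i^{2/q}$. These bounds grow geometrically from block to block, so
$\sum_j(p_j/\omega_j)^2\le C_AN^{-2}a_\infty^{2/q}$. The same holds for
$\omega_j'$ and $a_\infty'$. By (v), $\|(p_j)\|_\omega\le C_A/N$. Now
\eqref{eq:dual} and Theorem~\ref{th:lower} give
$$
\Big|\int bF\Big|\le C_AN^{n/q-1/2}\sup_{(u',v')\in\varepsilon\mathcal{K}}
\Big|\int b\,\big(\Pi(u',h)+\Pi(g,v')\big)\Big|.
$$
As $q>2n$, we can fix $N$ so that $C_AN^{n/q-1/2}\le1$. The image of
$\varepsilon\mathcal{K}$ under the left-hand side of \eqref{eq:linear} is a
convex, balanced, and weakly compact set of distributions. By the Hahn-Banach
theorem it contains $F$, and the claim is proved.

Let $\mathcal{F}(u,v)$ be the set of solutions of \eqref{eq:linear} in
$\varepsilon\mathcal{K}$. It is nonempty and convex. On bounded subsets of $X$ and
$X'$ the weak topology is that of convergence of Fourier coefficients, and so it
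is metrizable. The functions $D,D'$ depend continuously on finitely many Fourier
coefficients of $u,v$. Hence $(u,v)\mapsto(g,h)$ is weakly continuous. By
Lemma~\ref{le:weak}, the graph of $\mathcal{F}$ is closed.

By Ky Fan's theorem \cite{Fan}, a map with closed graph from a compact convex
subset of a locally convex space to its nonempty convex subsets has a fixed point.
So there is $(u_J,v_J)\in\mathcal{F}(u_J,v_J)$. For the corresponding pair
$(g^J,h^J)$, equation \eqref{eq:linear} reads
$$
\Pi(g^J+u_J,h^J+v_J)=f+\Pi(u_J,v_J)-\Pi(S_Ju_J,S_Jv_J).
$$
Let $J\to\infty$ along a subsequence for which $g^J$, $u_J$, $h^J$, and $v_J$
converge weakly. The sequences $S_Ju_J$ and $S_Jv_J$ have the same weak limits as
$u_J$ and $v_J$. By Lemma~\ref{le:weak} the right-hand side tends to $f$, and the
weak limits of $g^J+u_J$ and $h^J+v_J$ are the required factors.
\end{proof}

We now pass to $\R^n$. Let $X:=L^{p(\cdot)}(\R^n)$ and $\|f\|_{H^1}=1$. For
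$\ell>0$ put $I_\ell:=[-\ell,\ell]^n$. The reflections in the hyperplanes
$x_i=\ell$ generate $2^n$ isometries $\iota$ of the torus
$\R^n/(4\ell\mathbb{Z})^n$, and the cubes $\iota(I_\ell)$ tile this torus. Define a
space $X_\ell$ on it by
$$
\|F\|_{X_\ell}:=\sum_\iota\|(F\circ\iota)\chi_{I_\ell}\|_X,\quad\text{so that}\quad
\|F\|_{X_\ell'}=\max_\iota\|(F\circ\iota)\chi_{I_\ell}\|_{X'}.
$$
Folding the torus onto $I_\ell$ does not increase distances. Hence each of the
functions $(MF)\circ\iota$ is bounded on $I_\ell$ by
$C\sum_{\iota'}M((F\circ\iota')\chi_{I_\ell})$. So $X_\ell$ is admissible, and the
norms of $M$ are bounded uniformly in $\ell$.

By dilation, Theorem~\ref{th:periodic} holds on this torus with the same constant.
Thus the $4\ell$-periodization $f_\ell$ of $f$ satisfies
$$
f_\ell=\Pi(g_\ell,h_\ell),\qquad\|g_\ell\|_{X_\ell}+\|h_\ell\|_{X_\ell'}\le C.
$$
Along a sequence $\ell\to\infty$, the functions $g_\ell\chi_{I_\ell}$ and
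$h_\ell\chi_{I_\ell}$ converge weakly to some $g\in X$ and $h\in X'$ of norm at
most $C$.

The periodic kernel of $T$ differs from its Euclidean kernel by $O(\ell^{-n})$ on
$2I_\ell$. Therefore, on $\frac12I_\ell$,
$$
|Tg_\ell-T(g_\ell\chi_{I_\ell})|\le C\ell^{-n}\int_{2I_\ell}|g_\ell|
\le\frac{C}{\|\chi_{I_\ell}\|_X},
$$
where the last inequality uses the boundedness of $M$ on $X$. The right-hand side
tends to zero. Indeed, otherwise $1\in X$, which is impossible because $X'$
contains the nonintegrable function $\br{x}^{-n}$. The same argument applies to
$h_\ell$. Since $g_\ell$ and $h_\ell$ are bounded in $L^1_{\rm loc}$, we conclude
that
$$
f_\ell-\Pi(g_\ell\chi_{I_\ell},h_\ell\chi_{I_\ell})\to0
\quad\text{in }L^1_{\rm loc}(\R^n).
$$
Also $f_\ell\to f$ in $L^1_{\rm loc}(\R^n)$. By Lemma~\ref{le:weak},
$$
f=\Pi(g,h)=(ig)R_1h+hR_1(ig).
$$
This proves Part (b) and completes the proof of Theorem~\ref{Main}.

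\section{Concluding remarks}
\label{sec:concluding}
\begin{remark}
The proof of Part (b) used only that $L^{p(\cdot)}(\R^n)$ is admissible. So the
factors can be taken from $X$ and $X'$ for every reflexive Banach function space
$X$ such that $M$ is bounded on $X$ and $X'$. This includes $X=L^p(w)$ with
$1<p<\infty$ and $w\in A_p$.
\end{remark}

\begin{remark}
Complex scalars enter through the wave $G$, whose spectrum lies on one half of the
cone. Our argument therefore does not settle the problem with real valued factors.
Since it relies on a fixed point theorem, it also does not show that $g$ and $h$
can be chosen to depend continuously on $f$.
\end{remark}

\begin{remark}
Apart from oddness, two features of the Riesz transform were used: the geometry of
the cone $\Gamma$ in Lemma~\ref{le:density}, and the relation of $T_-T_+$ to the
wave operator, which leads to \eqref{eq:box}. It would be interesting to describe
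all homogeneous singular integrals for which strong factorization holds.
\end{remark}

\end{document}
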